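\documentclass{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}

\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Cu}{\mathcal{C}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Almost isometries of Teichm\"uller spaces]{Almost isometries between Teichm\"uller spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
All infinite-dimensional Teichm\"uller spaces are locally bi-Lipschitz equivalent. We prove that they are rigid under global bi-Lipschitz maps with a small universal constant. For every $\eta>0$ there is $\eps>0$ such that any $(1+\eps)$-bi-Lipschitz homeomorphism between Teichm\"uller spaces $T(X)$ and $T(Y)$ of dimension at least four is everywhere within distance $\eta$ of the isometry induced by a quasiconformal map $X\to Y$. The number $\eps$ depends neither on the topology nor on the geometry of the surfaces. The same holds for the little Teichm\"uller spaces of asymptotically conformal deformations, and a small additive error is allowed. We also show that a local almost isometry suffices to recover a surface without short geodesics, and that it does not suffice in general.
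\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a hyperbolic Riemann surface of finite or infinite type. A point $\sigma$ of the Teichm\"uller space $T(X)$ is a quasiconformal map $X\to X_\sigma$, taken modulo conformal maps of the target and homotopies that fix the ideal boundary. The Teichm\"uller distance $d$ is half the logarithm of the least dilatation. Maps whose Beltrami coefficients vanish at infinity define the {\it little} Teichm\"uller space $T_0(X)\subset T(X)$. We write $Q(X)$ for the Banach space of integrable holomorphic quadratic differentials. Its dual is the tangent space to $T(X)$.

Locally and up to bounded distortion, these spaces say almost nothing about $X$. Fletcher \cite{Fl} proved that every infinite-dimensional $T(X)$ is locally bi-Lipschitz to $l^\infty$. When $X$ has a pants decomposition with cuffs of bounded length, Alessandrini, Liu, Papadopoulos, Su and Sun \cite{ALPSS} showed that the Fenchel-Nielsen coordinates give a locally bi-Lipschitz homeomorphism of all of $T(X)$ onto $l^\infty$. \v Sari\'c \cite{Sar} showed that this homeomorphism takes $T_0(X)$ onto $c_0$.

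With no distortion, the picture is the opposite. Royden \cite{Roy} and Earle and Kra \cite{EK} proved that, apart from a few low-dimensional cases, isometries between finite-dimensional Teichm\"uller spaces come from maps between the surfaces. For biholomorphic maps this was extended to some infinite surfaces by Earle and Gardiner \cite{EG} and Lakic \cite{Lak}, and to all surfaces by Markovic \cite{Mar}. Between the two extremes lies the question of almost isometries (cf. the open problems in Fletcher and Markovic \cite{FM}): does rigidity survive a small distortion?

Call a map $F$ between metric spaces an {\it $\eps$-isometry} if its image is $\eps$-dense and
$$
|d(F\sigma,F\tau)-d(\sigma,\tau)|\leq\eps\,(1+d(\sigma,\tau))
$$
for all $\sigma,\tau$. A $(1+\eps)$-bi-Lipschitz homeomorphism is an example, but $F$ need not be continuous. A quasiconformal homeomorphism $g:X\to Y$, which we allow to reverse the orientation, induces an isometry $g_*:T(X)\to T(Y)$. We prove

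\vskip .2 cm

\noindent{\bf Theorem 1.} {\it For every $\eta>0$ there exists $\eps>0$ with the following property. Let $X$ and $Y$ be hyperbolic Riemann surfaces whose Teichm\"uller spaces have complex dimension at least four, possibly infinite. Let $F$ be an $\eps$-isometry from $T(X)$ to $T(Y)$, or from $T_0(X)$ to $T_0(Y)$. Then there is a quasiconformal homeomorphism $g:X\to Y$ such that
$$
d(F\sigma,g_*\sigma)\leq\eta
$$
for every $\sigma$ in the domain of $F$.}

\vskip .2 cm

\noindent{\bf Remark 1.} For a fixed surface of finite type, Eskin, Masur and Rafi \cite{EMR} and Bowditch \cite{Bow} proved that every quasi-isometry of $T(X)$ is at bounded distance from an isometry. Their constants depend on the topological type. Theorem 1 concerns small distortion only, but it is uniform over all surfaces. Our proof gives no explicit value of $\eps$.

\vskip .2 cm

Taking $\eta=1$ gives a universal gap between Teichm\"uller spaces.

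\vskip .2 cm

\noindent{\bf Corollary 1.} {\it There is a universal $\eps_0>0$ such that the following are equivalent for $X$ and $Y$ as above.
\begin{enumerate}
\item There is a quasiconformal homeomorphism $X\to Y$.
\item $T(X)$ and $T(Y)$ are $(1+\eps_0)$-bi-Lipschitz equivalent.
\item The Gromov-Hausdorff distance between $T(X)$ and $T(Y)$ is less than $\eps_0$.
\end{enumerate}}

\vskip .2 cm

Markovic derived his theorem from a classification of the complex-linear isometries between the spaces $Q(X)$. This classification is stable when $X$ has no short geodesics, and then Theorem 1 has a local form.

\vskip .2 cm

\noindent{\bf Theorem 2.} {\it For every $K>1$ and $c>0$ there exists $\eps>0$ with the following property. Let $X$ and $Y$ be hyperbolic Riemann surfaces, where $\dim Q(X)\geq4$ and $X$ has no closed geodesic shorter than $c$. Assume that there is a $(1+\eps)$-bi-Lipschitz real-linear isomorphism $Q(X)\to Q(Y)$, or a pointed $(1+\eps)$-bi-Lipschitz homeomorphism between neighborhoods of the base points of $T(X)$ and $T(Y)$. Then there is a $K$-quasiconformal homeomorphism $X\to Y$.}

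\vskip .2 cm

The lower bound $c$ cannot be omitted. We have

\vskip .2 cm

\noindent{\bf Proposition 1.} {\it For every $\eps>0$ there exists $c>0$ such that $Q(X)$ is $(1+\eps)$-isomorphic to $l^1$ whenever $X$ is a union of infinitely many geodesic pairs of pants with cuffs shorter than $c$.}

\vskip .2 cm

\noindent{\bf Remark 2.} Thus a planar surface and a surface of infinite genus can have Teichm\"uller spaces that are almost isometric near their base points. Theorem 1 is therefore a global statement, and it cannot be proved in a single tangent space.

\vskip .2 cm

We argue by contradiction with $\eps\to0$. In Section 3 the limit of the tangent spaces is shown to determine the geometric limits of the surfaces, which appear as its minimal $M$-ideals. The linearization by ultraproducts is in the spirit of Heinrich and Mankiewicz \cite{HM}, and the use of $M$-ideals is borrowed from Banach-Stone theory (cf. \cite{HWW}). In Section 4 the resulting local maps are assembled into one circle homeomorphism. In Section 5 we control the Fenchel-Nielsen coordinates of short geodesics by an induction on their length. Dilatations are estimated through limits of normalized lifts, as in the proof of \cite[Theorem 1]{Sar}.

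\section{Geometric limits and the Fenchel-Nielsen coordinates}

The symbol $\T$ stands for either $T$ or $T_0$. We fix a nonprincipal ultrafilter on $\mathbb N$. Limits in $n$, and the words ``bounded'' and ``almost all $n$'', refer to it. A quantity that tends to zero for every sequence of choices tends to zero uniformly in the choices, and we use this without comment.

A {\it frame} on $X=\HH/\Gamma$ is a positively ordered triple in $\partial\HH$. To {\it normalize} at a frame is to conjugate $\Gamma$ so that the triple is $(0,1,\infty)$. The projection of $i$ to $X$ is then the {\it center} of the frame. An increasing homeomorphism of $\partial\HH$ takes frames to frames, and it fixes $0,1,\infty$ once its source and target are normalized.

A {\it site} of a sequence of surfaces $X_n$ is a choice of one frame on each $X_n$. Two sites are {\it equivalent} if their centers stay at bounded distance in $X_n$. The normalized covering groups converge geometrically to a closed subgroup $H$ of $PSL_2(\mathbb R)$. By the Margulis lemma there are three cases.
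\begin{itemize}
\item At a {\it thick} site the injectivity radius is bounded below, $H$ is discrete and torsion-free, and $X_n$ converges to $C=\HH/H$. The {\it dimension} of the site is $\dim Q(C)$, which is finite exactly when $C$ has finite area. The site is {\it rigid} if its dimension is at least four.
\item At a {\it collar} site the centers stay at bounded distance from closed geodesics whose lengths tend to zero, and $H$ is a one-parameter hyperbolic group.
\item At a {\it parabolic} site $H$ is a one-parameter parabolic group. The centers are deep in cusps, or deep in collars and far from their core geodesics.
\end{itemize}

\begin{lemma}\label{lem:crit}
Let $h_n$ be increasing homeomorphisms of $\partial\HH$ that conjugate the covering groups of $X_n$ onto Fuchsian groups. If at every site the normalized $h_n$ converge to the identity, then they have equivariant quasiconformal extensions whose dilatations tend to $1$.
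\end{lemma}

\begin{proof}
The frames $(x,x+t,\infty)$ show that the quasisymmetry constants tend to $1$. Hence so do the dilatations of the Beurling-Ahlfors extensions, and those of the conformally natural extensions of Douady and Earle \cite{DE}.
\end{proof}

Let $\beta$ be a simple closed geodesic of length $l$. Choose a lift of $\beta$ and one point of $\partial\HH$ on each side of it. These choices are carried to other surfaces by boundary maps. Normalize so that the lift ends at $0,\infty$ and the two points are $1$ and $-e^t$. Then $l$ and $t$ are Fenchel-Nielsen coordinates of $\beta$, and we put
$$
z_\beta=(t+i\pi)/l\in\HH .
$$
Suppose that a normalized equivariant homeomorphism $f$ of $\partial\HH$ changes $(l,t,z_\beta)$ into $(l',t',z'_\beta)$. Set $\lambda=l'/l$ and $b=t'-\lambda t$. By equivariance and monotonicity,
\begin{equation}\label{eq:collar}
|\log f(e^u)-\lambda u|\leq l',\qquad |\log(-f(-e^u))-\lambda u-b|\leq l'
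\end{equation}
for all $u\in\mathbb R$. Moreover,
\begin{equation}\label{eq:z}
\frac{z'_\beta-\re z_\beta}{\im z_\beta}=\frac{b+i\pi}{\pi\lambda}.
\end{equation}

Let $M$ be the ultralimit of the spaces $(\T(X_n),d)$, pointed at their base points. A point of $M$ is represented by a sequence $\mu=(\mu_n)$ of Beltrami coefficients with $\sup\|\mu_n\|_\infty<1$. At any site, the normalized solutions of the Beltrami equations converge to an $H$-equivariant quasiconformal self-map of $\HH$. We call its boundary map the {\it trace} of $\mu$. By Lemma \ref{lem:crit}, two sequences define the same point of $M$ if and only if they have the same trace at every site. At a parabolic site every trace is the identity.

At a thick site of finite dimension the traces lie in $P=T(C)$. At a collar site they are described by the pairs $(\lambda,b)$ in (\ref{eq:collar}), and we identify the set $P$ of these pairs with $\HH$ by (\ref{eq:z}). In the coordinate $\log z$ an $H$-equivariant map descends to a map between tori, so affine maps are extremal. The Teichm\"uller distance on this $P$ is therefore half the hyperbolic distance $d_\HH$. The next lemma is a limiting form of Minsky's product regions theorem \cite{Min}.

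\begin{lemma}\label{lem:product}
Consider a collar site or a thick site of finite dimension, with centers $x_n$. Then $M$ is isometric to a product $P\times N$ with the maximum metric, and the projection $\pi:M\to P$ is the trace. There are balls $U_n$ about $x_n$, with radii tending to infinity, such that the points with the same $N$-coordinate as $\mu$ are those obtained by changing $\mu_n$ on $U_n$. For a collar site the injectivity radius tends to zero uniformly on $U_n$.
\end{lemma}

\begin{proof}
Seen from points far from the orbit $H\cdot i$, the group $H$ is close to a one-parameter parabolic group. We can therefore choose $R_n\to\infty$ so slowly that every site whose distance from $x_n$ is unbounded and at most $2R_n$ is parabolic. Let $U_n$ have radius $R_n$. The last assertion follows.

Let $\mu\#\nu$ be the sequence equal to $\mu_n$ on $U_n$ and to $\nu_n$ elsewhere. It has the trace of $\mu$ at sites equivalent to the given one, and the trace of $\nu$ at sites farther than $2R_n$ from $x_n$. All other sites are parabolic. So the point $\mu\#\nu\in M$ depends only on $\pi(\mu)$ and on the point $\nu\in M$.

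Any two points of $P$ have $H$-invariant coefficients that are continuous off a discrete set and whose pointwise Poincar\'e distance is at most the Teichm\"uller distance. Restrict them to the Dirichlet domains of $X_n$ centered at $i$, and extend them by the covering groups. The resulting coefficients converge to the original ones, locally uniformly off the discrete set. Hence $\pi$ is onto and
$$
d(\mu\#\nu,\mu'\#\nu')\leq\max\{d(\pi\mu,\pi\mu'),d(\nu,\nu')\}.
$$
Let $N=\{0\#\nu:\nu\in M\}$. The map $\#:P\times N\to M$ and its inverse $\mu\mapsto(\pi\mu,0\#\mu)$ are both $1$-Lipschitz.
\end{proof}

\section{The limit of the tangent spaces}

We use the following theorem of Markovic \cite{Mar}. {\it Let $C$ and $C'$ be hyperbolic Riemann surfaces, neither of which is a closed surface of genus $p$ with $q$ punctures and $2p+q\leq4$. Then every surjective complex-linear isometry $Q(C')\to Q(C)$ is the pull-back by a conformal map $C\to C'$, multiplied by a constant of modulus one.} We need two complements. The proof of the second is a real version of the equimeasurability argument of Rudin \cite{Rud} used in \cite{Mar}.

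\begin{lemma}\label{lem:real}
Let $\dim Q(C)\geq4$.
\begin{enumerate}
\item[(a)] The evaluations at two distinct points of $C$ are linearly independent on $Q(C)$.
\item[(b)] Every real-linear isometry $J:Q(C)\to Q(C')$ is complex-linear or antilinear.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For $C$ of finite area this follows from the Riemann-Roch theorem. It is therefore enough to show that a linear relation forces the area to be finite.

A relation gives a compactly supported vector field, smooth except for one or two simple poles, whose $\bar\partial$-derivative off the poles annihilates $Q(C)$. By Ahlfors' lemma (cf. \cite{GL}), a Beltrami differential that annihilates $Q(C)$ is $\bar\partial$ of a vector field of bounded hyperbolic length. The difference of the two fields is a meromorphic field $v\neq0$ whose length $|v|$ is bounded off a compact set. For the hyperbolic Laplacian, $\Delta\log|v|\geq1$ off the poles.

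Fix a large regular value $A$ of $|v|$ and let $f_s=\min(|v|/A,1)^s$ for $s>0$. Then $(s-\Delta)f_s\leq s\,m$, where $m$ is the area on $\{|v|>A\}$ plus the flux of $\log|v|$ across $\{|v|=A\}$. This measure is finite and independent of $s$. The maximum principle for bounded functions gives $f_s\leq(s-\Delta)^{-1}(s\,m)$, so $\int f_s\leq m(C)$. Letting $s\to0$ shows that the area is finite.

(b) Let $V\subset Q(C)$ be a complex subspace of dimension three. Identify real functionals on $V$ with elements of the complex dual $V^*$ by taking real parts. For $\varphi\in V$,
$$
\int_C\int_0^{2\pi}|\re(e^{i\theta}\varphi(x))|\,d\theta
=\int_{C'}\int_0^{2\pi}|\re(e^{i\theta}J\varphi(y))|\,d\theta .
$$
The cosine transform is injective on even measures (cf. \cite{Sch}). So the two families of functionals, weighted by their norms, define the same measure on the real projective space of $V^*$. The image of this measure in the complex projective plane $\mathbb P(V^*)$ is carried by the set $\Sigma$ of evaluations at points of $C$. A nonzero $\varphi$ has countably many zeros, so $\Sigma$ meets every projective line in a countable set.

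For $y$ in an open set of full measure, the map $\varphi\mapsto J\varphi(y)$ has real rank two. The functionals $\re(e^{i\theta}J\varphi(y))$ then span a real plane in $V^*$. This plane is either a complex line, or it projects to a circle in a projective line. The second case is excluded for almost every $y$ by the previous paragraph. Thus, on a small disk,
$$
J(i\varphi)=a\psi+b\bar\psi,\qquad \psi=J\varphi,
$$
where $a,b$ are smooth functions independent of $\varphi\in V$. Applying $\bar\partial$ gives $a_{\bar z}\psi+b_{\bar z}\bar\psi+b\,\overline{\psi'}=0$. If $b(y)\neq0$, then $|\psi'|\leq\mathrm{const}\,|\psi|$ near $y$, so no nonzero $\psi\in JV$ vanishes at $y$. This is impossible because $JV$ has real dimension six. Hence $b=0$ and $a=\pm i$. The sign is independent of $V$, since any two vectors lie in a common $V$.
\end{proof}

Let $Z(X)=L^\infty(X)/Q(X)^\perp=Q(X)^*$. Let $Z_0(X)$ be the closure in $Z(X)$ of the classes of compactly supported Beltrami differentials. The unit ball of $Q(X)$ is compact for locally uniform convergence, so $Z_0(X)^*=Q(X)$ by the Dixmier-Ng theorem. We write $[\mu]$ for the class in $Z(X)$, and $\langle\mu\rangle$ for the point of $T(X)$. If $\|\mu\|_\infty,\|\nu\|_\infty\leq r$ with $r$ small, then
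\begin{equation}\label{eq:chart}
d(\langle\mu\rangle,\langle\nu\rangle)=\|[\mu-\nu]\|+O(r^2),
\end{equation}
with a universal constant. Indeed, the Bers map is bounded and holomorphic, and it has the linear Ahlfors-Weill section near the origin (cf. \cite{GL}). So two coefficients of norm $O(r)$ with the same image in one of $Z(X)$ and $T(X)$ have images $O(r^2)$ apart in the other. Choosing extremal representatives gives both inequalities.

We also use the projection onto harmonic Beltrami differentials,
$$
B\mu(z)=\frac{12}{\pi}(\im z)^2\iint_\HH\frac{\mu(\zeta)}{(\zeta-\bar z)^4}\,dA(\zeta).
$$
It depends only on $[\mu]$, and it satisfies $[B\mu]=[\mu]$ and $\|B\mu\|_\infty\leq3\|[\mu]\|$. If $\mu$ vanishes on the hyperbolic ball of radius $R$ about $x$, then integrating the kernel gives
\begin{equation}\label{eq:local}
|B\mu(x)|\leq12e^{-R}\|\mu\|_\infty .
\end{equation}

Now let $F_n:\T(X_n)\to\T(Y_n)$ be bijective $\eps_n$-isometries that preserve the base points, where $0<\eps_n\to0$. Put $r_n=\sqrt{\eps_n}$. Let $E$ be the ultraproduct of the spaces $Z(X_n)$ if $\T=T$, and of the spaces $Z_0(X_n)$ if $\T=T_0$. By (\ref{eq:chart}), the map $([\mu_n])\mapsto(\langle r_n\mu_n\rangle)$ identifies $E$ with the ultralimit of $(\T(X_n),d/r_n)$. For $T_0$ we use that it is the trace of the corresponding linear subspace in the Bers embedding \cite{EGL}. Define $E'$ in the same way for $Y_n$. The maps $F_n$ induce a surjective isometry
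$$
L:E\to E',
$$
which is real-linear by the Mazur-Ulam theorem.

For a site $s$ with centers $x_n$, let $E_s\subset E$ be the closure of the set of $([\mu_n])$ with $\mu_n$ supported in balls of bounded radius about $x_n$. For $v=([\mu_n])\in E$, let $v_s$ be the locally uniform limit of $B\mu_n$ normalized at $s$. It is a bounded $H$-invariant harmonic Beltrami differential.

\begin{proposition}\label{prop:linear}
If $s$ is thick with limit $C$, then $v\mapsto[v_s]$ is an isometry of $E_s$ onto $Z_0(C)$. If $s$ is rigid, then $L(E_s)=E'_{s'}$ for a rigid site $s'$ of $Y_n$ with limit $C'$. On $E_s$ we have $L=\theta\iota_*$, where $|\theta|=1$ and $\iota:C\to C'$ is conformal or anticonformal.
\end{proposition}

\begin{proof}
If $v\neq0$, then $v_s\neq0$ at a site where $|B\mu_n|$ is almost maximal. If $v\in E_s$, then $v$ vanishes at all sites not equivalent to $s$, by (\ref{eq:local}). Thus $v\mapsto v_s$ is injective on $E_s$, and inequivalent sites give subspaces with zero intersection. By $H$-invariance, $E_s=0$ at a parabolic site and $\dim_{\mathbb C}E_s\leq1$ at a collar site.

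We claim that the unit ball of $E_s$ is the closure of the set of $([\mu_n])$ with $\|\mu_n\|_\infty\leq1$ and with bounded supports. Let $[\kappa_n]=[\nu_n]$, where $\kappa_n$ is supported in the ball of radius $R$ and $\|\nu_n\|_\infty\leq1$. Let $\chi_j$ be the characteristic function of the ball of radius $R+j$. Since $[(1-\chi_j)\nu_n]=[\kappa_n-\chi_j\nu_n]$, estimate (\ref{eq:local}) applies on both sides of the boundary of this ball. It gives
$$
|B((1-\chi_j)\nu_n)(x)|\leq12(1+\|\kappa_n\|_\infty)\,e^{-|\mathrm{dist}(x,x_n)-R-j|}.
$$
So the average of $[\chi_j\nu_n]$ over $1\leq j\leq k$ is within $O(1/k)$ of $[\nu_n]$. This proves the claim, and the same proof applies to $Z_0(C)$.

At a thick site, weak limits do not increase the supremum norm. Conversely, a compactly supported coefficient on $C$ is the limit of its transplants to $X_n$, which have the same supremum norm. With the claim, this proves the first assertion.

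We now use $M$-ideals in real Banach spaces, and recall the following facts from \cite[Sections I.1 and I.2]{HWW}. A closed subspace $I\subset E$ is an $M$-ideal if $E^*$ is the $l^1$-sum of $I^\perp$ and another subspace. Equivalently, given $\epsilon>0$ and vectors $v\in E$ and $u_1,u_2,u_3\in I$ of norm at most one, there is $u\in I$ with $\|v-u+u_j\|\leq1+\epsilon$ for all $j$. The intersection of two $M$-ideals is an $M$-ideal in each of them. If it is zero, then their sum carries the maximum norm.

{\it Each $E_s$ is an $M$-ideal.} By the claim we may assume that the $u_j$ are represented by coefficients of norm at most one supported in common balls of bounded radius. Represent $v$ by coefficients of norm at most one, and let $u$ be their restriction to these balls.

{\it Each nonzero $M$-ideal $I$ meets some $E_s$ nontrivially.} Take a unit vector $v\in I$ and a site with $v_s\neq0$. There is a functional $\phi(w)=\re(e^{i\theta}w_s(z))$ with $\phi(v)>0$. By truncation and (\ref{eq:local}), $\phi$ has the same norm on $E_s$ as on $E$. A unit vector $u\in E_s$ that almost attains this norm has $\|u+v\|>1$. Hence $I\cap E_s\neq0$.

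{\it For thick $s$, the space $E_s$ has no nontrivial $M$-ideal.} Its dual is $Q(C)$. If $\|\varphi\pm\psi\|=\|\varphi\|+\|\psi\|$ for both signs, then $\varphi\psi=0$, and one of the two differentials is zero.

Let $s$ be rigid. Then $L(E_s)$ is an $M$-ideal with no nontrivial $M$-ideal, so it is contained in some $E'_{s'}$. By dimension $s'$ is thick, and therefore $L(E_s)=E'_{s'}$. The adjoint is a surjective real-linear isometry $Q(C')\to Q(C)$. Apply Lemma \ref{lem:real}(b) and Markovic's theorem, using the mirror image of $C'$ in the antilinear case.
\end{proof}

\section{The boundary homeomorphism}

In this section and the next, $F=F_n:\T(X_n)\to\T(Y_n)$ are bijective $\eps_n$-isometries between spaces of dimension at least four, with $0<\eps_n\to0$. We often drop the index $n$. A {\it site of $X$} now means a sequence $\sigma_n\in\T(X_n)$ together with a site of the surfaces $X_{\sigma_n}$. Section 3 applies with the base points $\sigma_n$ and $F\sigma_n$.

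We first approximate the maps $\iota$ for finite $n$. For $x\in X_\sigma$, let $D$ be the ball about $x$ of radius $\frac12\min(1,\mathrm{inj}(x))$. The {\it defect} of an isometric embedding $a:D\to Y_{F\sigma}$ is
$$
\inf_{|\theta|=1}\ \sup_\nu\ \frac1{r_n}\,d\big(F\langle r_n\nu\rangle,\langle r_n\theta\,a_*\nu\rangle\big),
$$
where $\nu$ is supported in $D$ and $\|\nu\|_\infty\leq1$. Whenever such embeddings exist, choose one whose defect is within $1/n$ of the infimum, and call it the {\it chart} at $(\sigma,x)$.

\begin{lemma}\label{lem:charts}
Consider a rigid site of $X$ over $\sigma_n$, with $\iota:C\to C'$ as in Proposition \ref{prop:linear}. If $x_n\in X_{\sigma_n}$ converges to a point of $C$, then the charts at $(\sigma_n,x_n)$ converge to a restriction of $\iota$. The map $\iota$ is unchanged if $\sigma_n$ is moved by a distance $O(r_n)$. The map associated with $F^{-1}$ is $\iota^{-1}$.
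\end{lemma}

\begin{proof}
By Proposition \ref{prop:linear}, embeddings that converge to $\iota$ have defects tending to zero. Hence so do the charts $a_n$, and $L([\nu_n])=\theta'([a_{n*}\nu_n])$ for some $\theta'$ and all $\nu_n$ as above. These vectors lie in $E'_{s'}$ and are not all zero. So $a_n(x_n)$ stays at bounded distance from the centers of $s'$, and $a_n$ converges to an embedding $a$ into $C'$. It satisfies $\theta'[a_*\nu]=\theta[\iota_*\nu]$ for all $\nu$ supported in its domain. Thus $a$ and $\iota$ have the same orientation, and $a^*\psi$ is a fixed multiple of $\iota^*\psi$ for all $\psi\in Q(C')$. By Lemma \ref{lem:real}(a), $a=\iota$.

If $\sigma_n$ is moved by $O(r_n)$, the extremal changes of marking identify the limit surfaces. They also identify the spaces $E$ up to a translation, by the composition formula for Beltrami coefficients. The linear map $L$ is then the same, and so is $\iota$. The last assertion is clear.
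\end{proof}

Fix $\delta=10^{-3}$. On each half of the collar about a geodesic of length $l$, the hyperbolic metric is
$$
\frac{du^2}{u^2-l^2}+u^2d\vartheta^2,\qquad\vartheta\in\mathbb R/\mathbb Z .
$$
A cusp is the case $l=0$. To {\it open} a geodesic from length $l$ to length $l_1\leq\delta$, we use the collar with core length $l_1$ where $u\leq5\delta$, and interpolate between $l_1^2$ and $l^2$ on $5\delta\leq u\leq10\delta$. This can be done with curvature within $1/25$ of $-1$. By the Ahlfors-Schwarz-Yau lemma, the new hyperbolic metric is $1.03$-bi-Lipschitz to this model. Opening finitely many geodesics gradually, or twisting along them, gives a path in $\T(X)$.

A {\it region} $V$ of $X_\sigma$ is a component of the complement of a family of simple closed geodesics of length at most $2\delta$. It is {\it $c$-thick} if it contains no closed geodesic shorter than $c$. It is {\it large} if it has infinite area, or has genus $p$ and $q$ ends with $3p-3+q\geq4$. Its {\it truncation} $S$ is obtained by removing the parts $u<20\delta$ at its cusps and along its boundary. For a lift $\tilde V\subset\HH$, let $\Lambda(\tilde V)$ be its set of accumulation points in $\partial\HH$. This set is uncountable when $V$ is large. We use the markings to identify regions, and circles at infinity, for different $\sigma$.

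\begin{lemma}\label{lem:regions}
Fix $0<c\leq\delta$. For almost all $n$, every large $c$-thick region $V$ of every $X_\sigma$ determines a large $c/2$-thick subsurface $V'\subset Y_{F\sigma}$ with geodesic boundary, and a monotone bijection
$$
h_{\sigma,V}:\Lambda(\tilde V)\to\Lambda(\tilde V').
$$
It is equivariant under the stabilizers of $\tilde V$ and $\tilde V'$, and is defined up to deck transformations of $Y$. Corresponding boundary lengths differ by less than $c/10$. The construction commutes with passing to large subregions and to $F^{-1}$. The map $h_{\sigma,V}$ is unchanged along any path of $\sigma$, and under any step of size at most $r_n$, on which $V$ remains a $c$-thick region.
\end{lemma}

\begin{proof}
Any site centered at bounded distance from the truncations $S_n$ of such regions is rigid. Indeed, the injectivity radius is bounded below on $S_n$. If the diameters of $S_n$ are unbounded, then the limit surface has infinite area. Otherwise it contains $S_n$ as an incompressible subsurface.

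Fix $R>0$. By Lemma \ref{lem:charts}, the charts at points of the $R$-neighborhood of $S$ agree on their overlaps up to errors that tend to zero uniformly. Glue the charts at a net of points with a partition of unity and the center of mass. We obtain a map $G$ from this neighborhood to $Y_{F\sigma}$ whose lift is, on every unit ball, $C^1$-close to an isometry, with errors tending to zero uniformly. It is injective, because the charts of $F^{-1}$ return $G(x)$ to a point close to $x$.

In the limit $G$ is a restriction of an isometry between complete surfaces. So each boundary circle of $S$ goes close to the circle $u=20\delta$ about a cusp or a geodesic, and the two values of $l$ differ by $o(1)$. After a small adjustment, $G$ maps $S$ onto the truncation $S'$ of a subsurface $V'$ as in the statement. By Lemma \ref{lem:charts}, a step of size $r_n$ changes $G$ by a uniformly small amount. Along a path, therefore, the homotopy class of $G$ is constant and its lift changes by a bounded amount. The bound $2\delta$ could have been $3\delta$ so far, so all of this applies to $F^{-1}$ and $V'$.

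Cusps correspond to cusps. For suppose that a cusp on one side corresponds to a geodesic on the other. Open this geodesic gradually to length $\delta$. The correspondence persists along the path, and at its end the two values of $l$ differ by more than $\delta/2$, a contradiction.

The lifts $\tilde S$ and $\tilde S'$ are simply connected domains with locally connected boundaries. The quasiconformal map $\tilde G:\tilde S\to\tilde S'$ extends to a homeomorphism between their circles of prime ends. It takes horocycles to horocycles, and the other boundary arcs to such arcs. Collapsing the horocycles gives $h_{\sigma,V}$. Maps at bounded distance have the same boundary values, which proves the remaining assertions.
\end{proof}

Suppose that $h=h_n$ is an increasing homeomorphism of $\partial\HH$ that conjugates the covering group of $X_n$ onto that of $Y_n$. Composing with the boundary maps of the markings gives a conjugacy $h_\sigma$ between the groups of $X_\sigma$ and $Y_{F\sigma}$. We call a site of $X$ {\it good} if the normalized maps $h_{\sigma_n}$ converge to the identity. Good sites of $Y$ are defined using $h^{-1}$ and $F^{-1}$. A site equivalent to a good site is good.

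\begin{proposition}\label{prop:h}
After possibly replacing $Y_n$ by its mirror image, there are conjugacies $h_n$, for almost all $n$, such that all rigid sites of $X$ and of $Y$ are good.
\end{proposition}

\begin{proof}
{\it Step 1: a fixed $\sigma$.} Fix $c\leq\delta/2$. Call $(A,V)$ a {\it pair} if $A$ is a finite set of simple closed geodesics of $X_\sigma$ of length at most $\delta$, if $V$ is a large region bounded by geodesics of length at most $\delta$, and if $A$ contains every simple closed geodesic in $V$ shorter than $c$. Let $\sigma_A$ be obtained by opening $A$ to length $\delta$. Then $V$ is $c/2$-thick at $\sigma_A$, and remains so while further geodesics are opened. So $h_{\sigma_A,V}$ does not depend on $A$.

Let finite sets $A_j$ increase to the set of all simple closed geodesics shorter than $c$. Cut along those not in $A_j$, and let $V_j$ be the component containing a fixed point. The lifts $\tilde V_j$ increase to $\HH$. For large $j$, $(A_j,V_j)$ is a pair, and any given lift of the region of any pair lies in $\tilde V_j$. Normalize the maps $h_{\sigma_{A_j},V_j}$ so that they extend one another. They define a strictly monotone map on $\bigcup_j\Lambda(\tilde V_j)$. This set is dense, since $\tilde V_j$ lies in the convex hull of $\Lambda(\tilde V_j)$.

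Let $\mathfrak h_\sigma\subset\partial\HH\times\partial\HH$ be the closure of the graph of this map, with any jumps filled in. It contains no horizontal segment. Up to a deck transformation of $Y$, it contains the graph of $h_{\sigma_A,V}$ for every pair. It is unchanged when $c$ is decreased, because it is determined by its restriction to a dense set. Here each fixed $c$ is allowed for almost all $n$. Steps 2 and 3 use only $c\geq\delta/8$.

{\it Step 2: independence of $\sigma$.} Take $(A_j,V_j)$ for $\sigma$ and $c=\delta/2$. If $\sigma'$ is close to $\sigma$, these are pairs for $\sigma'$ and $c=\delta/4$. Represent the change of marking by a smooth map that is uniformly close to a local isometry. On the zones $5\delta\leq u\leq20\delta$ about $A_j$, adjust it to have the form $(u,\vartheta)\mapsto(u,\vartheta+\mathrm{const})$. It then extends isometrically over the opened collars, after a suitable twist along each geodesic of $A_j$.

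Thus, for $\sigma'$ sufficiently close to $\sigma$ and for all $j$, the point $\sigma'_{A_j}$ is within $r_n$ of a point obtained from $\sigma_{A_j}$ by twisting along $A_j$. The region $V_j$ stays $\delta/8$-thick during the twisting. By Lemma \ref{lem:regions}, $\mathfrak h_{\sigma'}=\mathfrak h_\sigma$ up to a deck transformation. Since $\T(X)$ is connected, we have a single relation $\mathfrak h$.

{\it Step 3: the inverse.} Let $\mathfrak h'$ be the relation constructed from $F^{-1}$. Keep $(A_j,V_j)$ as in Step 2. Then $(\emptyset,V_j')$ is a pair for $F\sigma_{A_j}$ and $c=\delta/8$. So $\mathfrak h'$ contains the graph of $h_{\sigma_{A_j},V_j}^{-1}$, up to a deck transformation of $X$. This transformation is independent of $j$, because $\mathfrak h'$ is single-valued off a countable set and $\Lambda(\tilde V'_j)$ is uncountable. We may therefore normalize $\mathfrak h'$ to be the transpose of $\mathfrak h$. Neither contains a horizontal segment, so $\mathfrak h$ is the graph of a homeomorphism $h$.

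The stabilizers of $\tilde V_j$ exhaust the covering group of $X$, and the same holds in the construction of $\mathfrak h'$. Hence $h$ conjugates one group onto the other. If $h$ is decreasing, replace $Y$ by its mirror image.

{\it Step 4: rigid sites are good.} Consider a rigid site with centers $x_n$, and fix a large $R$. Choose $c$ so small that the points on essential loops shorter than $2c$ are at distance more than $R$ from $x_n$, and likewise for the corresponding site of $Y$. We also require that the region $V_n\ni x_n$ cut out by all simple closed geodesics shorter than $c$ be large. Both conditions hold for small $c$, since the site is rigid. Then $h_{\sigma_n}$ extends the boundary values of a lift $\tilde G$ of the map in Lemma \ref{lem:regions}. We take $G$ to be defined at all points of $V_n$ outside the {\it thin part}, the set of points on essential loops shorter than $c$.

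Use the disk model, with $x_n$ lifted to $0$ and with the target normalized so that $\tilde G$ tends to the identity near $0$. Follow the ray from $0$ to a point $\xi$ of the circle until it first meets the thin part. On every unit interval its image is $C^1$-close to a geodesic. By hyperbolicity the whole image stays within $o(1)$ of a geodesic, whose initial direction is within $o(1)$ of $\xi$.

If the ray never meets the thin part, then $h_{\sigma_n}(\xi)=\xi+o(1)$. Otherwise it ends on a lifted component of the thin part, and its image ends in the corresponding component for $Y$ and $2c$. These components are convex and at distance at least $R-1$ from $0$, so their Euclidean diameters are $O(e^{-R})$. A fixed point $\xi'$ of the stabilizer of the first is mapped to a fixed point of the stabilizer of the second. So both $\xi'$ and $h_{\sigma_n}(\xi')$ are within $O(e^{-R})+o(1)$ of $\xi$.

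Since $R$ and $\xi$ are arbitrary and $h_{\sigma_n}$ is monotone, it converges to the identity. By Step 3 the same argument applies to $Y$.
\end{proof}

\section{The short geodesics}

It remains to treat the sites that are not rigid. The tangent spaces do not suffice for these. We use the following fact about products with the maximum metric.

\begin{lemma}\label{lem:metric}
Let $\Phi:P\times N\to P\times N'$ be a surjective isometry, let $\pi$ denote both projections to $P$, and let $\gamma:\mathbb R\to P$ be a unit speed geodesic. Suppose that for some $y_0\in N$ and $y_0'\in N'$, both $\pi\Phi(\gamma(t),y_0)$ and $\pi\Phi^{-1}(\gamma(t),y_0')$ stay at bounded distance from $\gamma(t)$. Then for every $y\in N$, the path $t\mapsto\pi\Phi(\gamma(t),y)$ is a unit speed geodesic at bounded distance from $\gamma(t)$.
\end{lemma}

\begin{proof}
The hypothesis holds for all points of $N$ and $N'$, with bounds that depend on the points. Write $\Phi(\gamma(t),y)=(a(t),b(t))$ and fix $t_0$. Write $\Phi^{-1}(\gamma(s),b(t_0))=(a'(s),b'(s))$. Then $d(a'(s),\gamma(s))=O(1)$ and
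$$
d(b'(s),y)\leq d(\gamma(s),a(t_0))\leq|s-t_0|+O(1).
$$
For $t>t_0$ and $s=(t+t_0)/2$ it follows that
$$
d(b(t),b(t_0))\leq d\big((\gamma(t),y),(a'(s),b'(s))\big)\leq\tfrac12(t-t_0)+O(1).
$$
Hence $d(a(t),a(t_0))=t-t_0$ for large $t$. Since $a$ is $1$-Lipschitz, this holds for all $t>t_0$.
\end{proof}

We identify curves and subsurfaces of $X$ and $Y$, and the choices defining $z_\beta$, by means of $h$. We write $l_\alpha(\sigma)$ for the geodesic length of a closed curve $\alpha$ on $X_\sigma$, which is zero if $\alpha$ surrounds a cusp. By Wolpert's lemma \cite{Wol}, a bounded change of $\sigma$ changes all lengths by a bounded factor.

\begin{proposition}\label{prop:thin}
All thick sites of $X$ and of $Y$ are good. If $\beta_n$ are simple closed geodesics with $l_{\beta_n}(\sigma_n)\to0$, then $d_\HH(z_{\beta_n}(\sigma_n),z_{\beta_n}(F\sigma_n))\to0$.
\end{proposition}

\begin{proof}
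We proceed in stages $k=3,2,1,0,-1$. At stage $k$ we know that all thick sites of $X$ and $Y$ of dimension greater than $k$ are good. For $k=3$ this is Proposition \ref{prop:h}. At a stage $k\geq0$ we prove the same in dimension $k$. At stage $-1$ we prove the second assertion.

Let $k\geq0$. By symmetry it is enough to consider a thick site of $X$, over $\tau_n$, whose limit $W$ has dimension $k$. Then $W$ has finite area, and it is the limit of subsurfaces $W_n\subset X_{\tau_n}$ bounded by geodesics whose lengths tend to zero. We mark $W_n$ by $W$. Since $\dim Q(X_n)>k$, the subsurface $W_n$ has a boundary geodesic $\beta=\beta_n$.

Let $\mathcal G$ be the group of compactly supported mapping classes of $W$. It acts isometrically on $\T(X_n)$ and $\T(Y_n)$. Fix a finite set $\Cu$ of closed curves on $W$, including the peripheral ones, whose lengths properly embed the space of marked hyperbolic structures on $W$ with geodesic boundary or cusps. Let $W_0\subset W$ be obtained by removing closed cusp neighborhoods. Let $l^*$ be the total geodesic length of $\Cu$ in the complete hyperbolic metric of $W_0$.

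For $\sigma\in\T(X_n)$ and $m\in\mathcal G$, call $(\sigma,m)$ {\it $X$-admissible} if $\sum_{\alpha\in m\Cu}l_\alpha(\sigma)\leq l^*$. Call it {\it $Y$-admissible} if the same holds for $F\sigma$. By the Schwarz lemma $(\tau_n,1)$ is $X$-admissible for almost all $n$. So is $(\sigma,1)$ whenever $X_\sigma$ contains a conformal copy of $W_0$ in the class of the marking. Define the {\it error} of $(\sigma,m)$ to be
$$
\max_{\alpha\in m\Cu}|l_\alpha(\sigma)-l_\alpha(F\sigma)|+d_\HH(z_\beta(\sigma),z_\beta(F\sigma)).
$$
At stage $-1$ we let $\beta_n$ be the given geodesics and omit $W$, $\Cu$ and $\mathcal G$. Admissibility on a side then means that $\beta$ has length at most $1$ on that side.

We claim that the supremum of the errors of admissible pairs tends to zero. This completes the stage. For $k=-1$ it gives the second assertion. For $k\geq0$ it shows that the marked structures of $W_n$ in $X_{\tau_n}$ and in $Y_{F\tau_n}$ both converge to $W$. Normalize the two representations of $\pi_1(W)$ to have the same limit. The maps $h_{\tau_n}$ match their attracting fixed points, which are dense in the limit. By monotonicity $h_{\tau_n}$ tends to the identity.

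Suppose that the claim fails. Then for some $\eta>0$ and almost all $n$ there are admissible pairs with error greater than $\eta$. Among them choose $(\sigma_n,m_n)$, and a side on which it is admissible, so that the length $l_n$ of $\beta$ on that side is more than half of the supremum over all such choices. The rest of the argument is symmetric, so we assume that the side is $X$. Changing the marking, we assume $m_n=1$. By our choice,
\begin{equation}\label{eq:minimal}
\text{a pair that is admissible on a side where $l_\beta\geq2l_n$ has error at most $\eta$.}
\end{equation}
We show that the error of $(\sigma_n,1)$ tends to zero, which is the desired contradiction.

{\it Case 1: $\lim l_n>0$.} The site on $\beta$ is thick. For $k\geq0$, the structures on $W_n$ lie in a compact family, and the limit surface contains $W$ as a subsurface with $\beta$ as a closed geodesic on its boundary. So for every $k$ the site has dimension greater than $k$, and it is good. The lengths of $\Cu$ and $\beta$ then have the same limits on both sides. Translate the point $-e^t$ along $\beta$ so that $0\leq t<l_n$, which changes $z_\beta$ by the same integer on both sides. The twists then have the same limit too, and the error tends to zero.

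{\it Case 2: $l_n\to0$.} Let $M$ and $M'$ be the ultralimits of $(\T(X_n),d)$ and $(\T(Y_n),d)$, pointed at $\sigma=(\sigma_n)$ and $F\sigma=(F\sigma_n)$. The maps $F_n$ induce a surjective isometry $\Phi:M\to M'$.

We first treat $z_\beta$. Write $M=P\times N$ by Lemma \ref{lem:product} at the collar site of $\beta$, so that $P=\HH$ and $\pi\sigma=i$. If $k\geq0$, compactness of the family of structures on $W_n$ gives quasiconformal embeddings $W_0\to X_{\sigma_n}$ in the class of the marking, with bounded dilatations and with injectivity radius bounded below on their images. Change the complex structure on the images to make the embeddings conformal. This gives a point of $M$, and we let $y_0$ be its $N$-coordinate. If $k=-1$, let $y_0$ be the $N$-coordinate of $\sigma$.

The balls $U_n$ of Lemma \ref{lem:product} miss the copies of $W_0$. So every point of $P\times\{y_0\}$ has $X$-admissible representatives. By (\ref{eq:z}) and (\ref{eq:minimal}), those over $\{\im z<1/2\}$ have error at most $\eta$. Let $p$ be one of these sequences.

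Since $Fp$ is at bounded distance from $F\sigma$, Wolpert's lemma shows that $l_\beta(F\sigma_n)$ is comparable to $l_n$ and that $\Cu$ has bounded length at $F\sigma_n$. Also, $z_\beta(F\sigma_n)$ is at bounded distance from $z_\beta(\sigma_n)$. Thus $M'=P\times N'$, where we use the coordinate $\lim(z_\beta-\re z_\beta(\sigma_n))/\im z_\beta(\sigma_n)$ on both sides. The construction of $y_0$ can now be repeated for $Y$. It gives $y_0'\in N'$ such that the points of $\{\im z<1/2\}\times\{y_0'\}$ have $Y$-admissible representatives with error at most $\eta$. Let $p'$ be one of them.

Every semicircle in $\HH$ stays at bounded distance from $\{\im z<1/2\}$. So Lemma \ref{lem:metric} applies to each geodesic semicircle through $i$, and it shows that $\pi\Phi\sigma$ lies on that semicircle. Hence $\pi\Phi\sigma=i$, which means
$$
d_\HH(z_\beta(\sigma_n),z_\beta(F\sigma_n))\to0 .
$$

It remains to compare the lengths of $\Cu$ when $k\geq0$. They are bounded on both sides. If some boundary length of $W_n$ has a positive limit on either side, then $W_n$ carries a thick site of dimension greater than $k$ on that side. This site is good, and we finish as in Case 1.

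Otherwise $W_n$ converges on both sides to a cusped structure on $W$. Apply Lemma \ref{lem:product} at these thick sites. It gives new decompositions $M=P\times N$ and $M'=P\times N'$, now with $P=T(W)$. An element $m\in\mathcal G$ is realized by maps with bounded dilatations and bounded supports. So $mp\in M$ has the same $N$-coordinate as $p$, and $\pi(mp)=m\,\pi p$.

The pairs $(mp_n,m)$ are $X$-admissible, and $l_\beta(mp_n)=l_\beta(p_n)$. By (\ref{eq:minimal}) their errors are at most $\eta$. Therefore $m^{-1}\pi\Phi(mp)$ lies in a compact subset of $P$ independent of $m$, and $\pi\Phi(mp)$ is at uniformly bounded distance from $m\,\pi p$. The same holds for $\Phi^{-1}$ and $p'$. So Lemma \ref{lem:metric} applies to the axis $\gamma$ of any pseudo-Anosov element of $\mathcal G$.

The foliations of $\gamma$ are uniquely ergodic. A Teichm\"uller geodesic at bounded distance from $\gamma$ has the same pair of projective foliations, and so coincides with $\gamma$ by Gardiner and Masur \cite{GM}. Writing $\sigma=(o,y)$, we conclude that the $1$-Lipschitz map $z\mapsto\pi\Phi(z,y)$ preserves every such axis. The pairs of endpoints of the axes are dense among pairs of projective measured foliations (cf. \cite{MP}), and a geodesic depends continuously on its pair \cite{GM}. So the map preserves every geodesic line through $o$, and it fixes $o$. This is also true for $k=0$, when $P$ is a point. The lengths of $\Cu$ thus have the same limits on both sides, and the error tends to zero.
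\end{proof}

\vskip .2 cm

\noindent{\it Proof of Theorem 1.} We first reduce to bijections. For small $\eps$, a maximal $10\eps$-separated set in $\T(X)$ is mapped by $F$ onto an $8\eps$-separated, $O(\eps)$-dense set. Partition both spaces into cells of diameter $O(\eps)$, each containing a ball about one point of the respective set. All cells have the cardinality of the continuum. Mapping cells bijectively onto corresponding cells changes $F$ by $O(\eps)$.

If the theorem fails for some $\eta$, there is therefore a sequence of counterexamples $F_n$, for $\eta/2$, as in Section 4. Let $h_n$ be given by Proposition \ref{prop:h}. We check that every site is good. Thick sites are good by Proposition \ref{prop:thin}. At a collar site, that proposition and (\ref{eq:z}) give $\lambda\to1$ and $b\to0$, so the site is good by (\ref{eq:collar}).

Consider a parabolic site in a cusp. Normalize so that the parabolic generator is $x\mapsto x+1$ on both sides. Then $h_{\sigma_n}(x)-x$ has oscillation at most $1$. The site is equivalent to one with frames $(x_n,x_n+y_n,\infty)$, where $y_n\to\infty$, and it is good. A parabolic site in a collar is, after scaling, equivalent to one with frames $(1,e^{\theta_n},\infty)$, where $\theta_n\to0$ and $l_{\beta_n}(\sigma_n)/\theta_n\to0$. It is good by (\ref{eq:collar}), because $\lambda\to1$.

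By Lemma \ref{lem:crit}, for every sequence $\sigma_n$ the maps $h_{\sigma_n}$ have equivariant extensions with dilatations tending to $1$. In particular, for almost all $n$, $h_n$ is the boundary map of a quasiconformal homeomorphism $g_n:X_n\to Y_n$. Moreover $d(F_n\sigma_n,g_{n*}\sigma_n)\to0$ for every sequence $\sigma_n$. This contradicts the choice of $F_n$. {\it End of proof of Theorem 1.}

\section{Local almost isometries}

\noindent{\it Proof of Theorem 2.} The infinitesimal Teichm\"uller metric is continuous, so the Bers chart is arbitrarily close to an isometry on a small ball. The adjoint of an almost isometric isomorphism of the spaces $Q$ therefore gives a local almost isometry. It is enough to treat the second hypothesis.

Suppose that there are counterexamples with $\eps_n\to0$. Choose $r_n\to0$ negligible compared with the radii of balls contained in the two neighborhoods. There is no additive error, so we again obtain a surjective linear isometry $L:E\to E'$. The sequence $X_n$ has no collar sites, and its thick sites are rigid. By the proof of Proposition \ref{prop:linear}, every nonzero $M$-ideal of $E$ has real dimension at least eight.

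A collar site $s$ of $Y_n$ would give an $M$-ideal $E'_s$ of real dimension at most two. It would be nonzero, as the coefficient $z/\bar z$ on the unit neighborhood of the core geodesic shows. So the closed geodesics of $Y_n$ are bounded below in length.

Apply the proof of Lemma \ref{lem:regions} at the base point with $V=X_n$. By the last paragraph cusps correspond to cusps, with no need to open geodesics. Hence $V'=Y_n$, and we obtain a conjugacy $h_n$ on the whole circle, which we may assume to be increasing. Step 4 of the proof of Proposition \ref{prop:h} shows that the thick sites are good. The other sites lie in cusps, and they are good as in the proof of Theorem 1. Lemma \ref{lem:crit} gives a contradiction. {\it End of proof of Theorem 2.}

\vskip .2 cm

\noindent{\it Proof of Proposition 1.} The annular cover for a cuff $\alpha$ is a flat cylinder in the coordinate $\zeta=\log z$. Let $p_\alpha[\mu]$ be the mean of the lift of $\mu$ over this cylinder. By Gardiner's formula (cf. \cite{GL}), its real part is a constant multiple of the derivative of the Fenchel-Nielsen coordinate $\log l_\alpha$. The functional $p_\alpha$ is the pairing with a Poincar\'e series of norm at most one. So $p=(p_\alpha):Z(X)\to l^\infty$ is the adjoint of a map $l^1\to Q(X)$ of norm at most one.

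For $a\in l^\infty$, let $j(a)$ be the class of the coefficient that equals $a_\alpha$, in the coordinate $\zeta$, on the standard collar of each cuff $\alpha$, and that vanishes elsewhere. Then $\|j\|\leq1$. The collar fills all but a fraction $O(c)$ of the cylinder, so $\|pj-\mathrm{id}\|=O(c)$. It remains to show that $p$ is injective for small $c$, since then $\|p^{-1}\|\leq1+O(c)$.

Otherwise take $c_n\to0$ and unit vectors $v_n\in\ker p\subset Z(X_n)$. There is a site $s$ with $v_s\neq0$. It is not parabolic. It is not thick either, because the thick limits are thrice-punctured spheres. So it is the collar site of a sequence of cuffs $\alpha_n$, and $v_s$ is a nonzero multiple of $\sin^2(\im\zeta)$. Its mean is then nonzero, while it equals $\lim p_{\alpha_n}(v_n)=0$. {\it End of proof of Proposition 1.}

\end{document}
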